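\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}
\numberwithin{theorem}{subsection}

\title{Type II smoothing without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Angenent, Daskalopoulos and \v Se\v sum continued Vel\'azquez'
$O(4)\times O(4)$ invariant mean curvature flow past its singularity, keeping
the mean curvature bounded.

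We study the flow out of an isolated singularity modeled on any strictly stable
and strictly minimizing hypercone, with no symmetry. Under a local sign
condition, which allows mean convex data and data on one side of the cone, the
flow is unique, is instantly smooth, and resolves the singularity by a
Hardt--Simon leaf. We give a necessary and sufficient condition on such data for
the mean curvature to stay bounded, and we show that the sign condition cannot
be omitted. It follows that for every $n\ge7$ there is a closed flow in
$\R^{n+1}$ that passes uniquely through a singularity with bounded mean
curvature.
\end{abstract}

\maketitle

\section{Introduction}

A family of hypersurfaces $M_t\subset\R^{n+1}$ is a mean curvature flow when its
normal velocity is its mean curvature vector,
\begin{equation}\tag{MCF}
 (\pd_t x)^\perp=\vec H .
\end{equation}
At the first singular time of a closed flow the second fundamental form $A$ is
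unbounded \cite{Hu}. One may ask whether its trace $H$ must be unbounded too
and, if not, whether the flow can be carried past the singularity with $H$ still
bounded.

For closed embedded surfaces in $\R^3$, Li and Wang \cite{LW} proved that $H$
blows up. In high dimensions this fails. Vel\'azquez \cite{V} constructed
Type~II singularities modeled on the Simons cones. On some of them $H$ blows up
(Guo--\v Se\v sum \cite{GS}), and on others it is bounded (Stolarski \cite{S1}).
Liu \cite{Liu} produced closed examples with bounded $H$ for all $n\ge7$, and
Huang \cite{Hua} extended Vel\'azquez' construction to a class of cones without
symmetry. Stolarski \cite{S2} showed that tangent flows are always minimal cones
when $H$ is bounded.

Less is known after the singular time. Chodosh, Daniels-Holgate and Schulze
\cite{CDS} described the flow out of a conical singularity whose outermost
expanders are smooth. A minimizing cone does not move, so their theory does not
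apply to it. The closest result to ours is that of Angenent, Daskalopoulos and
\v Se\v sum \cite{ADS}. For $O(4)\times O(4)$ invariant hypersurfaces in $\R^8$
with profile $x+K_0x^{2k-2}+o(x^{2k-2})$, where $K_0>0$ and $k\ge4$ is an
integer, and with matching second derivative bounds, they constructed one smooth
solution and proved that its mean curvature is bounded.

Here we remove the symmetry, the restrictions on the dimension and on $k$, and
the need for an asymptotic expansion of the data. We also prove uniqueness, and
we determine exactly when $H$ is bounded.

\subsection{Outline}
Let $\cC\subset\R^{n+1}$ be an area minimizing hypercone whose singular set is
the origin. Let $Y$ be its link, $\nu$ a unit normal, and $r=|x|$. Let
$\varphi>0$ satisfy $(\Delta_Y+|A_Y|^2)\varphi=\mu\varphi$ and
$\int_Y\varphi^2=1$. The Jacobi operator $L=\Delta+|A|^2$ of $\cC$ acts on
$\phi_b=r^{-b}\varphi$ by
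\begin{equation}\label{eq-L}
 L\phi_b=(b-\gamma)(b-\gamma')\phi_{b+2},\qquad
 \gamma+\gamma'=n-2,\quad \gamma\gamma'=\mu .
\end{equation}
Stability and Simons' bound $\mu\ge n-1$ give $1<\gamma\le\gamma'$. We assume
that $\cC$ is \emph{strictly stable}, i.e.\ $\gamma<\gamma'$, and \emph{strictly
minimizing} (see \S\ref{sec-inner-var}). All minimizing quadratic cones have
both properties \cite{HS}, \cite[\S2]{Liu}. For the Simons cone in $\R^8$ one
has $\gamma=2$ and $\gamma'=3$.

Near $\cC$ we write $(y,s)$ for the point $y\cos(s/r)+r\nu(y)\sin(s/r)$, where
$y\in\cC$ and $r=|y|$. The graph of a function $u$ on $\cC$ is the set
$\{s=u(y)\}$, the word ``above'' refers to the direction $\nu$, and
\[
 [u]=r^{-1}|u|+|\nabla u|+r|\nabla^2u| .
\]

Throughout, $M_0$ is the boundary of an open set and is a smooth hypersurface
away from the origin. If it is not compact, we require a uniform two-sided ball
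condition outside a compact set. Near the origin $M_0$ is the graph of a
function $u_0$ with $[u_0]=O(r^\alpha)$ for some $\alpha>0$. We denote its mean
curvature by $H_0$.

We call $M_0$ \emph{one-sided} if, for one of the two choices of $\nu$, there is
a smooth function $f$ with $[f]=O(r^\alpha)$ whose graph $N$ satisfies
\begin{equation}\label{eq-onesided}
 u_0\ge f\quad\text{and}\quad H_N:=\vec H_N\cdot\nu_N\ge0
 \qquad\text{near the origin,}
\end{equation}
and $u_0-f+H_N$ does not vanish identically in any neighborhood of the origin.
The main examples are $N=\cC$, when $M_0$ lies on one side of its tangent cone,
and $N=M_0$, when $M_0$ is mean convex near the origin. We set
\[
 \cA_R=\cC\cap\{R/2<r<R\},\qquad
 \cD(R)=R^{-n}\int_{\cA_R}\bigl(u_0-f+R^2H_N\bigr).
\]

A \emph{solution} is a unit-regular integral Brakke flow whose measures converge
to the area measure of $M_0$ as $t\searrow0$. For $m>1$ we put
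\[
 q=q(m)=\frac{m+\gamma}{2(1+\gamma)} .
\]

\subsection{Main Theorem}
{\itshape Assume that $M_0$ is one-sided.
\begin{enumerate}
\item[(i)] For some $T>0$ there is exactly one solution $M_t$ on $[0,T]$, and it
is smooth for $t>0$.
\item[(ii)] The distance $\rho(t)=\dist(0,M_t)$ is positive and is $o(\sqrt t)$.
As $t\searrow0$, the hypersurfaces $M_t/\rho(t)$ converge locally smoothly to a
Hardt--Simon leaf. Moreover
$\rho(t)^{1+\gamma}\ge c\,t^{\gamma/2}\cD(\sqrt t)$.
\item[(iii)] For every $m>1$ the following three bounds, as $R,t\searrow0$, are
equivalent:
\[
 \cD(R)=O(R^m),\qquad \rho(t)=O(t^q),\qquad
 \sup_{M_t\cap B_{\sqrt t}}|H|=O(t^{q-1}).
\]
\item[(iv)] One has $\sup_{0<t\le T}\sup_{M_t}|H|<\infty$ if and only if $H_0$
is bounded and $\cD(R)=O(R^{\gamma+2})$.
\end{enumerate}}

For $N=M_0$, part (iv) says that $H$ stays bounded exactly when $H_0$ is bounded
and
\[
 \int_{M_0\cap B_R}|H_0|=O(R^{n+\gamma}).
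\]
A bound on $H_0$ alone is therefore not enough.

The data of \cite{ADS} are one-sided with $N=\cC$ and $\cD(R)\asymp R^{2k-2}$,
so that $q=k/3$. For every real $k>3/2$ the flow is thus unique and smooth, with
$\rho\asymp t^{k/3}$, and \emph{$H$ is bounded if and only if $k\ge3$}.

For an invariant singularity that forms with bounded $H$, our hypotheses hold
automatically.

\begin{corollary}\label{cor-through}
Let $\cC$ be a minimizing $O(n_1)\times O(n_2)$ invariant quadratic cone. Let
$M_t$, $-T\le t<0$, be any closed embedded invariant flow with bounded mean
curvature. Assume that at time $0$ it is singular only at the origin, and that
its parabolic rescalings there converge to $\cC$ with multiplicity one. Then for
a short time it has a unique continuation, which is smooth for $t>0$ and has
bounded mean curvature.
\end{corollary}

Liu \cite{Liu} constructed such flows for all $n\ge7$. Hence in each of these
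dimensions there is a closed flow, defined for $|t|\le T$, that is singular only
at $(0,0)$ and has uniformly bounded mean curvature.

\subsection{Data that change sign}
One would like to drop \eqref{eq-onesided} altogether. This is possible under a
nondegeneracy condition, but not in general. With $n_*=n-2\gamma$ and a small
$r_0>0$, define
\begin{equation}\label{eq-kappa0}
 \kappa_0(t)=\frac{2}{\Gamma(n_*/2)(4t)^{n_*/2}}
 \int_{\cC\cap B_{r_0}}u_0\,\phi_\gamma\,e^{-r^2/4t}.
\end{equation}

\begin{theorem}\label{thm-sign}
Assume that $[u_0]=O(r^{m-1})$ for some $m>1$.
\begin{enumerate}
\item[(a)] Suppose that $|\kappa_0(t)|\ge c\,t^{(m+\gamma)/2}$ for small $t$.
Then for a short time the solution is unique and smooth, and
$|\kappa_0(t)|^{-1/(1+\gamma)}M_t$ converges to one of the two normalized leaves
$\Sigma_{\pm1}$ of \S\ref{sec-inner-var}. The mean curvature is bounded if and
only if $m\ge\gamma+2$.
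\item[(b)] Suppose that $u_0=r^m\sin(\log r)\,\varphi$ near the origin. If
$m=\gamma+2$, so that $H_0=O(r^\gamma)$, then no solution has essentially
bounded mean curvature on any interval $(0,T)$. If $\cC$ is a quadratic cone,
the same holds for every $m>1$ and every invariant solution.
\end{enumerate}
\end{theorem}

Part (a) applies to $u_0=r^m\psi+o(r^m)$ whenever $\psi$ is a function on $Y$
with $\int_Y\psi\varphi\ne0$. Part (b) shows that for invariant flows no order
of tangency to the cone can replace a sign or nondegeneracy condition. We do not
treat data that are minimal near the origin, and we do not know whether
Corollary~\ref{cor-through} holds without symmetry.

Section~\ref{sec-formal} contains the formal picture and the results we quote.
We construct barriers in Section~\ref{sec-barriers}. In Section~\ref{sec-smooth}
they yield a Liouville theorem, and from it smoothness and uniqueness. The mean
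curvature is estimated in Section~\ref{sec-H}, and Theorem~\ref{thm-sign} is
proved in Section~\ref{sec-sign}.

The division into three regions comes from \cite{V,ADS}, and weights
$r^{-\beta}$ with $\gamma<\beta<\gamma'$ were used to estimate $H$ in
\cite{S1,ADS}. Perturbed Hardt--Simon leaves serve as barriers in
\cite{Sz,ES,Hua}. Choosing a doubling scale is a device from the theory of
backward Harnack inequalities \cite{FSY}.

\section{Formal asymptotics and preliminaries}\label{sec-formal}

\subsection{Outer variables}
A graph over $\cC$ moves by mean curvature when $u_t=\cM[u]$. Here $\cM$ is a
quasilinear elliptic operator, $\cM[u]=(1+O([u]))H$, and the linearization of
$\cM$ at $0$ is $L$. We fix a small $\eta_0\in(0,1)$. By smoothness and scaling,
\begin{equation}\label{eq-M}
 \bigl|\cM[u+v]-\cM[u]-Lv\bigr|\le C\,([u]+[v])\,\frac{[v]}r
 \qquad\text{if }[u],[v]\le2\eta_0 .
\end{equation}

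\subsection{Intermediate variables}
For $r\sim\sqrt t$ one expects $u_t\approx Lu$. The substitution
$u=\phi_\gamma G$ turns $u_t=Lu$ into
\begin{equation}\label{eq-G}
 G_t=G_{rr}+\frac{n_*-1}{r}G_r
 +\frac{1}{r^2\varphi^2}\operatorname{div}_Y(\varphi^2\nabla_YG).
\end{equation}
Strict stability means that $n_*>2$. We show in Lemma~\ref{lem-linear} that
bounded solutions are continuous at the vertex, and that \eqref{eq-kappa0} gives
the value at the vertex of the solution with initial data $u_0/\phi_\gamma$.

\subsection{Inner variables}\label{sec-inner-var}
Hardt and Simon \cite[Theorems 2.1 and 3.2]{HS} proved that each component of
$\R^{n+1}\setminus\cC$ contains a smooth connected minimizing hypersurface that
meets every ray of that component once, transversally. For a strictly stable
cone, strict minimality means that these two hypersurfaces can be dilated so
that near infinity they are graphs of $\pm\phi_\gamma(1+o(1))$. We call them
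$\Sigma_{\pm1}$. By elliptic estimates the expansion may be differentiated.

Let $F$ be the continuous function that is homogeneous of degree $1+\gamma$,
equals $\pm1$ on $\Sigma_{\pm1}$, and vanishes on $\cC$. Its level sets
$\Sigma_\kappa=\{F=\kappa\}$, including $\Sigma_0=\cC$, are the \emph{leaves}.
We have
\begin{equation}\label{eq-F}
 |F|\asymp r^\gamma\dist(\cdot,\cC),\qquad
 F(y,s)=(1+o(1))\,\frac{s}{\phi_\gamma(y)}\quad\text{as }s/r\to0 .
\end{equation}

Matching with the intermediate region suggests that
$M_t\approx\Sigma_{\kappa_0(t)}$ for $r\ll\sqrt t$. If $u_0\sim r^m$, this
predicts $\rho\sim t^q$ and $H\sim\rho'\sim t^{q-1}$, with $q\ge1$ exactly when
$m\ge\gamma+2$. This computation is only motivation and is not used below.

\subsection{Weak solutions}
We write $Z$ for the space-time support of a Brakke flow, $Z_t$ for its slices,
$Q_R(t)=\overline B_R\times[t-R^2,t]$, and $Q_R=Q_R(0)$. By Huisken's
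monotonicity formula our solutions have bounded area ratios at scales below $1$.
A \emph{flow} will be a unit-regular integral Brakke flow with a fixed bound on
its area ratios, such as a rescaled solution or a limit of these. We use the
following standard facts.

\begin{enumerate}
\item[(W1)] Every sequence of flows has a subsequence that converges to a flow,
and the supports converge locally in Hausdorff distance \cite{I,SW}.
\item[(W2)] Call a smooth moving hypersurface a \emph{strict upper barrier} if
its upward velocity exceeds the upward component of its mean curvature vector.
Then $Z$ cannot make a first contact from below at an interior point of such a
barrier. The same holds for lower barriers \cite[\S10]{I}, \cite{HW}.
\item[(W3)] Where a limit of flows is smooth with multiplicity one, the
convergence is smooth \cite{W}. If a flow is supported in a connected smooth
minimal hypersurface and has multiplicity one on a fixed open part of it, then
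it has multiplicity one everywhere, by the constancy theorem.
\item[(W4)] If $M_0\cap B_R(x)$ is a graph over a hyperplane with small gradient
and $|A|\le1/R$, then in $B_{cR}(x)\times[0,cR^2]$ every solution is a smooth
graph with small gradient and $|A|\le C/R$ \cite[Theorem 1.5]{INS}, \cite{EH}.
\end{enumerate}

Solutions exist. Indeed, approximate $M_0$ by smooth closed hypersurfaces with
locally bounded area ratios that agree with it in $B_j\setminus B_{1/j}$, evolve
them by elliptic regularization \cite{I}, and apply (W1) and (W4).

A flow is \emph{regular at scale $R$} at time $t$ if in
$\{R/2<r<R\}\times(t-R^2,t]$ it is a multiplicity one graph over $\cC$ with
$[u]\le\eta_0$. By (W1) and (W3) there is an $\eta_1>0$ such that
\begin{equation}\label{eq-regular}
 \parbox{0.8\textwidth}{a flow that is regular at scale $R$, and has
 $|F|\le\eta_1R^{1+\gamma}$ on $Z\cap Q_R(t)$, is regular at all scales in
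 $[R/4,R/2]$.}
\end{equation}

\section{Barriers}\label{sec-barriers}

\subsection{Fixing the parameters}
We fix
\[
 \delta=\tfrac12\min\{1,\alpha,\gamma'-\gamma\},\qquad \beta=\gamma+\delta .
\]
By \eqref{eq-L}, $L\phi_\beta<0<L\phi_{\gamma-\delta}$. For
$b\in\{\gamma-\delta,\gamma,\beta\}$ we construct in \S\ref{sec-weights} smooth
positive functions $\Psi_b$ on $\R^{n+1}\setminus\{0\}$, homogeneous of degree
$-b$ and equal to $\phi_b(y)$ near $\cC$. The Jacobi operator of every leaf
$\Sigma$ acts on them by
\begin{equation}\label{eq-Psi}
 L_\Sigma\Psi_\beta\le-c\,r^{-\beta-2},\qquad
 L_\Sigma\Psi_{\gamma-\delta}\ge c\,r^{\delta-\gamma-2}.
\end{equation}

When $M_0$ is not assumed to be one-sided we take $f=0$ and $N=\cC$. To measure
height above $N$ we use
\[
 F_N(y,s)=F\bigl(y,\,s-\chi(s/r)f(y)\bigr),
\]
where $\chi$ is a fixed cutoff that equals $1$ near $0$, and $F_N=F$ away from
$\cC$. Then \eqref{eq-F} holds with $F_N$, $N$, $s-f$ in place of $F$, $\cC$,
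$s$. Also $F_N-F=o(r^{1+\gamma})$ as $[f]\to0$.

Where a flow is a graph with $[u]\le\eta_0$, the function $w=u-f$ satisfies
\begin{equation}\label{eq-w}
 w_t-\cL w=\cM[f]\ge0 .
\end{equation}
After rescaling to $r\sim1$, the linear operator $\cL$ is uniformly elliptic,
its leading coefficients are Lipschitz in space, and its other coefficients are
bounded. Hence Aronson's upper and interior lower Gaussian bounds \cite{Ar}
apply to \eqref{eq-w}.

\subsection{Matching a graph with a leaf}\label{sec-cap}
Let $C_0\ge1$, let $K_0$ be large, let $K_1=(16C_0)^{1/\delta}K_0$, and let
$\lambda$ be small. Suppose that the graph of $g+v$ is a strict upper barrier on
$\{K_0\lambda\le r\le r_*\}$, where $g=O(r^{1+\alpha})$ and
\[
 \lambda^{1+\beta}\phi_\beta\le v\le C_0\lambda^{1+\beta}\phi_\beta
 \qquad\text{for }r\le K_1\lambda .
\]
Let $\kappa(t)$ have positive derivative and lie between
$\frac14K_0^{-\delta}\lambda^{1+\gamma}$ and twice that number. Then
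$\Sigma_{\kappa(t)}$ is a strict upper barrier. It lies strictly above $M_0$ in
$B_{K_1\lambda}$. By \eqref{eq-F} it lies below the graph at $r=K_0\lambda$ and
above the graph at $r=K_1\lambda$. The lower of the two hypersurfaces is
therefore an upper barrier in all of $B_{r_*}$.

We conclude that \emph{if a solution lies strictly below the graph of $g+v$ at
$t=0$ and on $r=r_*$, then it does so throughout $K_1\lambda\le r\le r_*$.} The
mirror statement holds for lower barriers.

\subsection{Barriers in the outer region}
The next lemma always applies with $m=1+\alpha$.

\begin{lemma}\label{lem-outer}
Suppose that $[u_0]=O(r^{m-1})$ with $m>1$. There is an $r_0>0$ such that for
small $t$ every solution is smooth with bounded curvature outside $B_{r_0}$, and
\begin{equation}\label{eq-apriori}
 |F|\le C(r^2+t)^{(m+\gamma)/2}\qquad\text{on }Z_t\cap B_{r_0}.
\end{equation}
For each $\theta>0$ and $t\le T_\theta$, the solution is a graph on
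$\{\theta\sqrt t\le r\le r_0\}$, with
$[u]\le\min\{\eta_0,C_\theta r^{m-1}\}$.
\end{lemma}

\begin{proof}
By (W4) the solution is smooth with bounded curvature outside $B_{r_0}$. For
some $K$ it is also a graph with small gradient and $|A|\le C/r$ on
$\{K\sqrt t\le r\le r_0\}$.

Fix $C_1$ with $2|u_0|\le C_1r^m\varphi$. For small $R$ and $0\le t\le R^2$ put
\[
 v=C_1S^p\phi_\beta,\qquad S=r^2+R^2+K't,\qquad p=\frac{m+\beta}2,\qquad
 \lambda^{1+\beta}=C_1R^{m+\beta}.
\]
Then $\lambda=o(R)$. By \eqref{eq-L},
\[
 v_t-Lv\ge\Bigl(\frac c{r^2}+\frac{pK'-C}{S}\Bigr)v\ge\frac{c\,v}{r^2}
\]
once $K'$ is large. Moreover
$[v]\le Cv/r\le C\bigl(r^{m-1}+(\lambda/r)^{1+\beta}\bigr)$. By \eqref{eq-M},
the graphs of $\pm v$ are strict barriers on $\{K_0\lambda\le r\le r_0\}$ if
$K_0$ is large and $r_0$ is small. Now \S\ref{sec-cap} gives
$|F|\le CR^{m+\gamma}$ on the part of $Z$ in the parabolic boundary of
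$B_R\times[0,R^2]$. The leaves are barriers, so the same bound holds inside.
This proves \eqref{eq-apriori}.

By \eqref{eq-apriori} and (W3), the parabolic rescalings of the solution about
$(0,0)$ converge to $\cC$, smoothly for $r,t>0$. So $K$ may be replaced by any
$\theta$. At scale $r$, the function $u$ solves a homogeneous linear parabolic
equation with uniformly H\"older coefficients, and $|u|\le Cr^m$. Interior
Schauder estimates bound $[u]$ where $t\sim r^2$. Where $t\ll r^2$, the maximum
principle gives $|u-u_0|\le Cr^{m-2}t$. There we subtract the first order Taylor
polynomial of $u_0$ and apply the interior estimates at scale $\sqrt t$.
\end{proof}

\subsection{Barriers in the inner region}

\begin{lemma}\label{lem-inner}
Let a flow be defined near $\overline B_K\times(-\infty,0]$. If $F\le b$ on
$Z\cap\{r=K\}$, then $F\le b$ on $Z\cap\{r\le K\}$. The same holds for lower
bounds.
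\end{lemma}

\begin{proof}
Suppose that $\kappa_*=\sup_{Z\cap\{r\le K\}}F>b$.

First let $\kappa_*\ne0$. Choose $\sigma>0$ so that
$[\kappa_*-2\sigma,\kappa_*+\sigma]$ contains neither $0$ nor $b$. For
$\kappa\in[\kappa_*-\sigma,\kappa_*]$ let $S_\kappa$ be the upward normal graph
of $\epsilon\Psi_\beta$ over $\Sigma_\kappa$. If $\epsilon$ is small, then on
$S_\kappa\cap\overline B_K$ we have $\kappa<F<\kappa+\sigma/2$ and, by
\eqref{eq-Psi}, $H\le-c\epsilon$. Decreasing $\kappa$ slowly from $\kappa_*$
gives a strict upper barrier that starts above $Z$ and does not meet $Z$ on
$r=K$. We may start it arbitrarily early. So in $\overline B_K$ the set $Z$
misses every $S_\kappa$ at all times. Hence $F\le\kappa_*-\sigma/2$ there, a
contradiction.

Now let $\kappa_*=0$. For small vectors $p$ the function $F(\cdot-p)$ is still
bounded by a negative constant on $Z\cap\{r=K\}$. The preceding argument,
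applied to the translated leaves, gives $F(x-p)\le0$ on $Z\cap\{r\le K\}$ for
all small $p$. Thus this set stays a fixed distance below $\cC$, which
contradicts $\kappa_*=0$.
\end{proof}

\subsection{Barriers in the intermediate region}
The next lemma carries a bound on $F_N$ from the boundary of a ball to its
center. It does not assume that the flow is smooth.

\begin{lemma}\label{lem-half}
There is a $\Lambda>1$, and for each $\epsilon>0$ an $\eta>0$, with the
following property. Suppose that $[f]\le\eta(r/R)^\delta$ and $\cM[f]\ge0$ for
$r\le R$. Let
\[
 0<\kappa\le\eta R^{1+\gamma},\qquad -1\le a,\qquad a+\epsilon\le b\le1 .
\]
If a flow satisfies $F_N\ge a\kappa$ in
$\overline B_R\times[t-\Lambda R^2,t]$, and $F_N\ge b\kappa$ on the lateral
boundary of this cylinder, then
\[
 F_N\ge\tfrac12(a+b)\kappa\qquad\text{on }Z_t\cap B_R .
\]
For $f=0$ the mirror statement for upper bounds holds as well.
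\end{lemma}

\begin{proof}
Take $R=1$ and let the final time be $0$. Put $\lambda=\kappa^{1/(1+\gamma)}$
and $g=b-a$. On $\{K\lambda\le r\le1\}\times[-\Lambda,0]$ define
\[
 v=\kappa\phi_\gamma P,\qquad
 P=b-\frac g8(2-r^\delta)+\frac{g\,t}\Lambda
 -g\Bigl(\frac{K\lambda}r\Bigr)^\delta .
\]
Then $|P|\le6$ and $[v]\le C(\lambda/r)^{1+\gamma}$. From \eqref{eq-L} and
\eqref{eq-M} we get
\[
 \frac{\cM[f+v]-v_t}{\kappa\phi_{\gamma+2}}
 \ge g\Bigl\{c\,r^\delta+c\Bigl(\frac{K\lambda}r\Bigr)^\delta
 -\frac{r^2}\Lambda\Bigr\}
 -C\eta r^\delta-C\Bigl(\frac\lambda r\Bigr)^{1+\gamma}.
\]
Fix $\Lambda\ge2/c$. The right side is positive if $K=K(\epsilon)$ is large and
$\eta$ is small. So the graph of $f+v$ is a strict lower barrier.

For large $K$, \eqref{eq-F} shows that $F_N\le\kappa(P+g/16)$ below this graph,
and $F_N\ge\kappa(P-g/16)$ above it. We have $P\le a-g/8$ for $t=-\Lambda$ and
for $r=K\lambda$, and $P\le b-g/8$ for $r=1$. Hence $Z$ lies above the graph on
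the parabolic boundary, and therefore everywhere. With $K'=32^{1/\delta}K$ we
obtain
\[
 F_N\ge\bigl(b-\tfrac38g\bigr)\kappa\qquad
 \text{on }Z\cap\{K'\lambda\le r\le1,\ -\Lambda/32\le t\le0\}.
\]

Suppose that the lemma fails along a sequence with $\eta\to0$. Then
$\lambda\to0$. Rescale by $\lambda$ and pass to a limit, in which $a$ and $b$
converge too. We get an ancient flow with $F\ge b-3g/8$ on $r=2K'$ that contains
a point of $\overline B_{K'}$ where $F\le b-g/2$. This contradicts
Lemma~\ref{lem-inner}.
\end{proof}

\subsection{Matching the intermediate and inner regions}

\begin{lemma}\label{lem-limit}
Consider flows in $B_R\times(t_1,t_2]$ with $|F|\le\kappa_i\to0$ on their
supports $Z^i$. Suppose that each is a multiplicity one graph with
$[u]\le\eta_0$ in $\{R/2<r<R\}$. Then there are a subsequence and a solution $G$
of \eqref{eq-G}, with $|G|\le1$, such that
\[
 F(x_i)/\kappa_i\to G(x,t)\qquad\text{whenever}\quad
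 Z^i\ni(x_i,t_i)\to(x,t)\in B_R\times(t_1,t_2].
\]
This includes the case $x=0$.
\end{lemma}

\begin{proof}
By (W3) the flows converge smoothly to $\cC$ away from the vertex. By
\eqref{eq-F} and interior estimates, a subsequence of
$u_i/(\kappa_i\phi_\gamma)$ converges smoothly there to a solution $G$. This
settles the case $x\ne0$.

Let $x=0$ and $\epsilon>0$, and put $b=G(0,t)-\epsilon$. Since $G$ is continuous
at the vertex, there is a $\sigma>0$ with the following property. For each
$\theta\in(0,\sigma)$ and all large $i$, we have $F\ge b\kappa_i$ on
$Z^i\cap\{r=\theta\}$ during $[t_i-\sigma,t_i]$.

Start from the bound $F\ge a\kappa_i$ with $a=-1$. As long as $b-a\ge\epsilon$,
Lemma~\ref{lem-half} halves $b-a$ in $B_\theta$, at the cost of a time
$\Lambda\theta^2$. If $\theta$ is small, we reach $b-a<\epsilon$ by time $t_i$.
Hence $\liminf F(x_i)/\kappa_i\ge G(0,t)-2\epsilon$. The upper limit is treated
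in the same way.
\end{proof}

\subsection{The solution stays above \texorpdfstring{$N$}{N}}

\begin{proposition}\label{prop-positive}
If $M_0$ is one-sided, then for every solution there are $r_1,T>0$ such that
$F_N>0$ on $Z_t\cap B_{r_1}$ for $0<t\le T$.
\end{proposition}

\begin{proof}
By \eqref{eq-L} and \eqref{eq-M}, the graph of $f-\lambda^{1+\beta}\phi_\beta$
is a strict lower barrier on $\{K_0\lambda\le r\le r_0\}$ if $K_0$ is large and
$r_0$ is small. Fix such an $r_0$.

We first find a sphere on which $w>0$. Since $w(\cdot,0)\ge0$, the upper
Gaussian bound for \eqref{eq-w} gives $w\ge-Ce^{-c_0/t}$ on $r=r_0/2$, for some
$c_0>0$. Apply \S\ref{sec-cap} on the time interval $[0,t]$, with
$\lambda^{1+\beta}$ a large multiple of $e^{-c_0/t}$. For any fixed $r_1<r_0/4$
and small $t$ we get $w\ge-C(r_1)e^{-c_0/t}$ on $\{r_1/2\le r\le2r_1\}$.

There are arbitrarily small $r_1$ such that $u_0-f+H_N$ is positive at some
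point with $r=r_1$. Let $w_1$ solve \eqref{eq-w} on $\{r_1/2<r<2r_1\}$, with the
initial values of $w$ and zero lateral values. The lower Gaussian bound gives
$w_1\ge c(r_1)e^{-C_2r_1^2/t}$ on $r=r_1$. By scaling, $C_2$ does not depend on
$r_1$. The maximum principle gives $w\ge w_1-C(r_1)e^{-c_0/t}$. We choose $r_1$
with $C_2r_1^2<c_0$. Then $w>0$ on $r=r_1$ for small $t>0$.

Now apply \S\ref{sec-cap} in $B_{r_1}$ and let $\lambda\to0$. This gives
$F_N\ge0$ on $Z_t\cap B_{r_1}$. Let $\theta=(2\Lambda)^{-1/2}$. By
Lemma~\ref{lem-outer} and the strong maximum principle, $w>0$ for
$\theta\sqrt t\le r\le r_1$ and small $t>0$. Finally, Lemma~\ref{lem-half} with
$R=\theta\sqrt t$, $a=0$, $b=1$ and a small $\kappa$ gives $F_N>0$ on
$Z_t\cap B_R$.
\end{proof}

We call a solution \emph{positive} if, for some $\theta_0\in(0,1)$ and all small
$t>0$,
\begin{equation}\label{eq-positive}
 F_N>0\qquad\text{on }Z_t\cap B_{\theta_0\sqrt t}.
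\end{equation}
Until \S\ref{sec-integral} we use only this consequence of
Proposition~\ref{prop-positive}.

\section{Smoothness and uniqueness of the solution}\label{sec-smooth}

\subsection{A Liouville theorem}

\begin{theorem}\label{thm-liouville}
If $\eta_1$ is small enough, the following holds. Suppose that a flow in
$\R^{n+1}\times(-\infty,0]$ is regular at all scales $R\ge1$ at time $0$, and
that
\[
 0\le F\le\eta_1R^{1+\gamma}\qquad\text{on }Z\cap Q_R\text{ for all }R\ge1 .
\]
Then it is a static leaf $\Sigma_\kappa$, $\kappa\ge0$, with multiplicity one.
\end{theorem}

After rescaling, this applies to any smooth ancient flow on one side of $\cC$
whose blow-down is $\cC$ with multiplicity one. For quadratic cones with
$n\ge9$, Park \cite{P} proved that such a flow is a leaf if it is also mean
convex, and he expected that hypothesis to be unnecessary.

\begin{proof}
We first show that $F$ is bounded on $Z$ when $\eta_1$ is small. Otherwise there
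are flows $Z^i$ that satisfy the hypotheses with constants $\eta_i\to0$, and on
each of which $F$ is unbounded. Let $\omega_i(R)=\sup_{Z^i\cap Q_R}F$. Since
$\omega_i$ grows at most like $R^{1+\gamma}$, we can choose $R_i\ge i$ with
\[
 \omega_i(R_i)\ge i,\qquad \omega_i(R_i)\le2^{2+\gamma}\omega_i(R_i/2).
\]
Rescale by $R_i$ and apply Lemma~\ref{lem-limit} with
$\kappa_i=\omega_i(R_i)R_i^{-1-\gamma}\le\eta_i$. The limit satisfies $G\ge0$
and $\sup G\ge2^{-2-\gamma}$. So $G(0,0)>0$, by Lemma~\ref{lem-linear}. On the
other hand $Z^i_0$ contains a point $x_i\in B_1$, and
$G(0,0)=\lim F(x_i)/\omega_i(R_i)=0$. This is a contradiction.

Now let $F\le b$ on $Z$, with $b>0$. Rescale by any $R_i\to\infty$, and apply
Lemma~\ref{lem-limit} with $\kappa_i=bR_i^{-1-\gamma}$. Each fixed $(x,t)\in Z$
is carried to $(0,0)$ in the limit, so $F(x)=bG(0,0)$. Thus $Z$ lies in a single
leaf, and (W3) finishes the proof.
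\end{proof}

\subsection{Asymptotics in the inner region}

\begin{proposition}\label{prop-structure}
A positive solution is smooth for small $t>0$, and $0<\rho(t)=o(\sqrt t)$.

Let $t_i\to0$ and $R_i\to0$, with $\rho(t_i)\le CR_i$. Then a subsequence of
$M_{t_i}/R_i$ converges to a leaf $\Sigma_\kappa$, $\kappa\ge0$, locally in
Hausdorff distance and in $C^2_{\rm loc}(\R^{n+1}\setminus\{0\})$. If
$R_i\le C\sqrt{t_i}$, the rescaled flows converge smoothly away from the origin
to that static leaf.
\end{proposition}

\begin{proof}
Let $\varrho(t)$ be the supremum of the radii $R\le\sqrt t/2$ for which
$\sup_{Z\cap Q_R(t)}|F|\ge\eta_1R^{1+\gamma}$, or $0$ if there are none. By
Lemma~\ref{lem-outer} we have $\varrho(t)=o(\sqrt t)$. By that lemma and
\eqref{eq-regular}, the solution is regular at all positive scales in
$[\varrho(t),\sqrt t/2]$. Hence $\rho(t)\le\varrho(t)$. Also $\rho(t)>0$, by
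\eqref{eq-positive}.

Rescale about $(0,t_i)$ by radii $R_i'$ with
$\varrho(t_i)\le R_i'=o(\sqrt{t_i})$. By \eqref{eq-positive}, every limit
satisfies the hypotheses of Theorem~\ref{thm-liouville}, so it is a static leaf.
For $R_i'=\varrho(t_i)$ this leaf is $\Sigma_{\eta_1}$, which is smooth. By
(W3), the solution is therefore smooth in $B_{\varrho(t)}$ for small $t$, and
$\rho\asymp\varrho$.

If $R_i=o(\sqrt{t_i})$, we take $R_i'=\max\{R_i,\varrho(t_i)\}\asymp R_i$. If
$R_i\ge c\sqrt{t_i}$, we use Lemma~\ref{lem-outer}.
\end{proof}

We record some consequences for positive solutions. As $(x,t)\to(0,0)$ on the
solution,
\begin{equation}\label{eq-small}
 r|A|\le C,\qquad r|H|\to0,\qquad (\rho^2)'\to0 .
\end{equation}
Here we used that $|\rho'|\le\max_{r=\rho}|H|$ almost everywhere. Where
$\rho(t)/r$ is small the solution is a graph, and $[u]\to0$ as $r$, $t$ and
$\rho(t)/r$ tend to $0$.

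Let $\cP=\pd_t-\Delta-|A|^2$ on $M_t$, where $\pd_t$ is the normal time
derivative. Then $\cP H=0$. A function $\Psi$ on $\R^{n+1}$ satisfies
$\cP\Psi=-\tr_{TM}D^2\Psi-|A|^2\Psi$, and on a leaf this expression equals
$-L_\Sigma\Psi$. So \eqref{eq-Psi} and Proposition~\ref{prop-structure} give
\begin{equation}\label{eq-PPsi}
 \cP\Psi_\beta\ge c\,r^{-\beta-2},\qquad
 \cP\Psi_{\gamma-\delta}\le-c\,r^{\delta-\gamma-2}\qquad\text{near }(0,0).
\end{equation}

\subsection{Uniqueness}
Let $S$ be a hypersurface with reach at least $cr$, and let $d\ll r$ be the
distance to it. Let $V$ and $k_j$ be its velocity and principal curvatures in
the direction $Dd$. Then $\pd_td=-V$ and
$-\Delta_{\R^{n+1}}d=\sum k_j/(1-k_jd)$. Since $D^2d(Dd,\cdot)=0$, along $M_t$
we get
\begin{equation}\label{eq-dist}
 \cP d=H_S-V+\bigl(|A_S|^2-|A|^2\bigr)d
 +O\Bigl(\frac{d^2}{r^3}+\frac{|\nabla d|^2}r\Bigr).
\end{equation}
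Here $\nabla$ is the gradient on $M_t$, and the quantities on $S$ are evaluated
at the nearest point.

\begin{proposition}\label{prop-unique}
Two positive solutions $M^1_t$, $M^2_t$ with the same initial data agree for a
short time.
\end{proposition}

\begin{proof}
Let $d=\dist(\cdot,M^1_t)$ on $M^2_t$. Let $\psi$ be a smooth positive function
on $\R^{n+1}\setminus\{0\}$ that equals $\Psi_\beta$ near $0$ and $r$ near
infinity. Then $d/\psi$ tends to $0$ at infinity, and uniformly as $t\to0$.

Suppose that $d$ does not vanish on any interval $(0,T)$. Then for any $K$ there
are $t_i\to0$ and $x_i\in M^2_{t_i}$ at which $e^{-Kt}d/\psi$ attains its
positive maximum over $(0,t_i]$. At these points
\begin{equation}\label{eq-max}
 \frac{\nabla d}d=\frac{\nabla\psi}\psi,\qquad
 \frac{\cP d}d\ge K+\frac{\cP\psi}\psi .
\end{equation}

Let $d_i=d(x_i,t_i)$. We claim that $d_i=o(|x_i|)$. If not, then along a
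subsequence $d_i\ge c|x_i|$, so
$R_i=\max\{|x_i|,\rho^1(t_i)\}\asymp d_i\to0$. After rescaling by $R_i$, the two
solutions converge to leaves, and these leaves are distinct because
$d_i\asymp R_i$. Maximality gives $d\le CR_i(R_i/r)^\beta$ near the origin, so
the distance between the leaves is $O(r^{-\beta})$ at infinity. By \eqref{eq-F}
it is comparable to $r^{-\gamma}$. This proves the claim.

Thus \eqref{eq-dist} applies at $(x_i,t_i)$, with $H_S=V$. By
Proposition~\ref{prop-structure}, $r^2(|A_S|^2-|A|^2)$ is small when $r$, $t$
and $d/r$ are small. So \eqref{eq-PPsi} contradicts \eqref{eq-max} if
$|x_i|\le r_2$, where $r_2>0$ does not depend on $K$. If $|x_i|\ge r_2$, then
$\cP d/d$ and $\cP\psi/\psi$ are bounded independently of $K$, and
\eqref{eq-max} fails for large $K$. Hence $M^2_t\subset M^1_t$. Exchanging the
two solutions gives equality.
\end{proof}

A unit-regular flow that agrees at some time with a smooth flow of bounded
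geometry continues to do so, by (W4) and the maximum principle. Part (i) of the
Main Theorem, and the first two sentences of part (ii), now follow from
Propositions~\ref{prop-positive}, \ref{prop-structure} and~\ref{prop-unique}.

\section{Sharp bounds on the mean curvature}\label{sec-H}

In this section the solution is positive, and all times and radii are small.

\subsection{A lower bound for \texorpdfstring{$\rho$}{rho}}

\begin{lemma}\label{lem-harnack}
For each $\sigma\in(0,1)$ there are $c,C>0$ with the following property. Let
$\tau\ge0$ and $\sigma R^2\le t-\tau\le R^2/\sigma$. Suppose that
$\rho(t)\le cR$, and that $F_N\ge0$ on $Z\cap(B_{2R}\times[\tau,t])$. Then the
solution is a graph over $\cA_R$ during $[\tau,t]$, and
\[
 R^{\gamma-n}\int_{\cA_R}\bigl(w(\cdot,\tau)+R^2H_N\bigr)
 \le C\rho(t)^{1+\gamma}.
\]
\end{lemma}

\begin{proof}
Call the left side $I$, and define $\theta$ by $\Lambda\theta^2=\sigma/2$. By
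\eqref{eq-small} we have $\rho\le2cR$ on $[\tau,t]$. If $c$ is small, the
solution is therefore a graph on $\{\theta R/2\le r\le2R\}$ during this
interval.

Since $w\ge0$, the lower bound for the Green function of \eqref{eq-w} on this
annulus gives $F_N\ge c_1I$ on $r=\theta R$ during the second half of
$[\tau,t]$. We have $I\le CR^{1+\gamma}$. So, after decreasing $c_1$, we may
apply Lemma~\ref{lem-half} in $B_{\theta R}$ with $a=0$, $b=1$ and
$\kappa=c_1I$. At a point of $M_t$ closest to the origin it gives
$c_1I/2\le F_N\le C\rho(t)^{1+\gamma}$.
\end{proof}

\subsection{Bounding \texorpdfstring{$H$}{H} at a doubling scale}
The data may be very degenerate, so $\rho(t)$ may be much smaller than $t^q$.
For this reason we work at a scale determined by $H$ itself. Put
$\theta_1=\theta_0/10$. For a given time $t$ define
\[
 E(R)=\sup_{Z\cap Q_R(t)}(r/R)^\beta|H| ,
\]
with $E(R)=0$ if the set is empty.

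\begin{lemma}\label{lem-doubling}
Suppose that $R\le\theta_1\sqrt t$, that $E=E(R)>0$, and that
$E(4R)\le4^\gamma E$. Then
\begin{align}
 \rho(t)^{1+\gamma}&\ge c\,ER^{2+\gamma},\label{eq-D1}\\
 |H|&\le CE\,(R/r)^\gamma\qquad\text{on }M_t\cap\overline B_R.\label{eq-D2}
\end{align}
\end{lemma}

\begin{proof}
Rescale so that $R=1$ and the given time is $0$. Then $|H|\le CEr^{-\beta}$ and
$F_N>0$ on $Z\cap Q_4$, and $[f]\le Cr^{2\delta}$. Put $\lambda=\rho(0)\le1$. By
\eqref{eq-small} and $\beta>1$, the rescaled $E$ tends to $0$ with the original
time.

\smallskip
\emph{Step 1: proof of \eqref{eq-D1}.} Suppose that $\lambda^{1+\gamma}=o(E)$
along a sequence of original times tending to $0$. Then $\lambda\to0$, so the
flows converge smoothly to $\cC$ away from the vertex. A subsequence of $H/E$
converges smoothly on $\{0<r<4\}\times(-16,0]$.

By Lemma~\ref{lem-harnack}, $w(\cdot,\tau)/E\to0$ in
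$L^1_{\rm loc}(\{0<r<2\})$ for each $\tau\in(-9,0)$. Since $w_t=(1+o(1))H$, the
limit of $H/E$ vanishes on $\{0<r<2\}\times(-9,0]$.

Fix $\theta\in(0,1)$ and $\epsilon>0$. By \eqref{eq-PPsi}, the function
\[
 E\,\Psi_\beta\,\bigl(\epsilon+Ce^{-c(t+2)/\theta^2}\bigr)
\]
is a supersolution for $\cP$ on $\{r\le\theta\}\times[-2,0]$. Far along the
sequence it dominates $|H|$ on the parabolic boundary, and hence inside. It
follows that $E\le\bigl(C\epsilon+Ce^{-c/\theta^2}+o(1)\bigr)E$. This is
impossible for small $\epsilon$ and $\theta$.

\smallskip
\emph{Step 2: distance from the cone.} Fix a large $K$. Define $e=[u]$ where
$r\ge K\rho(t)$, and $e=1$ elsewhere. We claim that
\begin{equation}\label{eq-e}
 e\le C\bigl((\lambda^\delta+|t|)\,r^{-\delta}+r^\delta\bigr)
 \qquad\text{on }Z\cap Q_1 .
\end{equation}

Let $K\rho(t)\le r\le1$. Apply Lemma~\ref{lem-harnack} at scale $3r/2$ with
$\tau=t-r^2$. Then integrate the bound
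$|w_t|\le CEr^{-\beta}\le C\lambda^{1+\gamma}r^{-\beta}$ over $[\tau,t]$. The
result is
\[
 r^{-n-1}\int_{\cA_{3r/2}}|u(\cdot,t)|
 \le C\Bigl(\frac{\rho(t)+\lambda}r\Bigr)^{1+\gamma}+Cr^{2\delta}.
\]
At scale $r$ all derivatives of $u$ are bounded, by
Proposition~\ref{prop-structure}. We use the interpolation inequality
$\|u\|_{C^2}\le C\|u\|_{L^1}^{1/2}\|u\|_{C^k}^{1/2}$, valid for large $k$.
Since $\gamma>1$ and $e\le1$, we obtain
\[
 e\le C\Bigl(\frac{\rho(t)+\lambda}r+r^\delta\Bigr).
\]
This also holds when $r<K\rho(t)$.

Next, $|\rho'|\le C\lambda^{1+\gamma}\rho^{-\beta}$ implies
$\rho(t)^{1+\beta}\le\lambda^{1+\beta}+C\lambda^{1+\gamma}|t|$. If
$\lambda\le r$ and $|t|\le r^\delta$, it follows that
\[
 \rho(t)/r\le C(\lambda/r)^{(1+\gamma)/(1+\beta)}\le C(\lambda/r)^\delta ,
\]
which gives \eqref{eq-e}. In the remaining cases \eqref{eq-e} follows from
$e\le1$.

\smallskip
\emph{Step 3: proof of \eqref{eq-D2}.} Since $L\phi_\gamma=0$, we have
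$|\cP\Psi_\gamma|\le Ce\,r^{-\gamma-2}$. Put
\[
 U=\Psi_\gamma+K'(\lambda^\delta+|t|)\Psi_\beta-K'^2\Psi_{\gamma-\delta}.
\]
By \eqref{eq-PPsi}, on $Z\cap Q_1$ we have
\[
 r^{\gamma+2}\,\cP U\ge-Ce+cK'(\lambda^\delta+|t|)r^{-\delta}
 -CK'r^{2-\delta}+cK'^2r^\delta .
\]
By \eqref{eq-e} this is nonnegative for large $K'$. Choose $\theta$ so that
$K'^2\Psi_{\gamma-\delta}\le\Psi_\gamma/2$ for $r\le\theta$. Then
$U\ge cr^{-\beta}$ on the parabolic boundary of $B_\theta\times[-1,0]$. The
maximum principle gives $|H|\le CEU$ inside. At $t=0$ we have $r\ge\lambda$, so
$U\le Cr^{-\gamma}$. For $\theta\le r\le1$ the bound \eqref{eq-D2} is immediate.
\end{proof}

\subsection{Bounding \texorpdfstring{$H$}{H} in the three regions}

\begin{proposition}\label{prop-H}
Let $m>1$. Suppose that for every $K>1$ and all small $t$,
\begin{equation}\label{eq-base}
 |H|\le C_Kt^{m/2-1}\qquad\text{for }K^{-1}\sqrt t\le r\le K\sqrt t .
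\end{equation}
Then $|H|\le C_K't^{q-1}$ for $r\le K\sqrt t$. If in addition $m\ge\gamma+2$ and
$H_0$ is bounded, then $H$ is bounded for a short time.
\end{proposition}

\begin{proof}
By \eqref{eq-small}, $\sup_{M_\tau\cap B_{\sqrt\tau}}r^\beta|H|\to0$ as
$\tau\to0$. So we may compare $H$ with a multiple of $\Psi_\beta$ in the region
$\{r\le\sqrt\tau,\ 0<\tau\le t\}$. By \eqref{eq-base} this gives
\[
 |H|\le Ct^{(m-2+\beta)/2}\,r^{-\beta}\qquad\text{for }r\le\sqrt t .
\]
Fix $t$, and put $a=C_3t^{(m-2-\gamma)/2}$. If $C_3$ is large, then
$E(R)<aR^\gamma$ for $\theta_1\sqrt t\le R\le4\theta_1\sqrt t$. Let $R$ be the
largest radius below $\theta_1\sqrt t$ with $E(R)\ge aR^\gamma$, and let $R=0$
if there is none.

For $R<r\le\theta_1\sqrt t$ we have
$|H|\le E(r)\le ar^\gamma\le Ct^{m/2-1}$. This bound and \eqref{eq-base} suffice
outside $\overline B_R$, because $m/2\ge q$.

If $R>0$, then $E(R)=aR^\gamma$ and $E(4R)\le4^\gamma E(R)$. By \eqref{eq-D1},
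$\rho(t)\ge c\,a^{1/(1+\gamma)}R^2$. So on $M_t\cap\overline B_R$,
\eqref{eq-D2} gives
\[
 |H|\le CaR^{2\gamma}\rho(t)^{-\gamma}\le Ca^{1/(1+\gamma)}=Ct^{q-1}.
\]

Finally let $q\ge1$, and let $H_0$ be bounded. It remains to bound $H$ in
$\{K\sqrt t\le r\le r_2\}$ for one $K$ and one small $r_2$. Since $|A|\le C/r$,
in this region
\[
 \cP\bigl(1+K^2t/r^2\bigr)\ge(K^2-C)\,r^{-2}\ge0
\]
if $K$ is large. Compare $H$ with $C(1+K^2t/r^2)+\epsilon\Psi_\beta$. The last
term dominates $|H|\le C/r$ near the corner $(0,0)$, and $H$ is bounded on the
rest of the parabolic boundary. Letting $\epsilon\to0$ completes the proof.
\end{proof}

\subsection{An integral estimate}\label{sec-integral}

\begin{lemma}\label{lem-L1}
If $M_0$ is one-sided and $\cD(R)=O(R^m)$ with $m>1$, then \eqref{eq-base}
holds.
\end{lemma}

\begin{proof}
Let $d$ be the distance to $N$, multiplied by a cutoff function of
$\dist(\cdot,N)/r$ so that it is smooth above $N$. Then $|\cP d|\le C/r$. Fix
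$p$ with $2p>m+n$, and a cutoff $\zeta$ that is supported in a small ball
$B_{r_2}$ and equals $1$ near the origin. For $t\le C_4R^2$, with $C_4$
arbitrary, put
\[
 \psi=\zeta\,\Psi_\beta\,(1+r^2/R^2)^{-p},\qquad J(t)=\int_{M_t}d\,\psi .
\]
We have $(\pd_t+\Delta+|A|^2)\psi=-\cP\psi+2\vec H\cdot D\psi$. So
\eqref{eq-small} and \eqref{eq-PPsi} imply
\[
 J'\le\int_{M_t}\bigl\{\psi\,\cP d+d\,(\pd_t+\Delta+|A|^2)\psi\bigr\}
 \le\int_{M_t}\psi\Bigl(\cP d-\frac{c\,d}{r^2}\Bigr)+\frac{CJ}{R^2}+CR^{2p}.
\]

Given $\epsilon>0$, choose $K$ large and $r_2$ small so that
$[u]+[f]\le\epsilon$ for $K\rho/2\le r\le2r_2$. For $K\rho\le r\le r_2$ we have
$d\asymp w$ and $|\nabla d|\le C(|\nabla w|+w/r)$. Since $w\ge0$, Taylor's
formula gives $|\nabla w|^2\le C\epsilon w/r$. Hence \eqref{eq-dist} yields
\[
 \cP d\le H_N+C\epsilon\,d/r^2\le H_N+\tfrac12c\,d/r^2
 \qquad\text{for }r\ge K\rho ,
\]
if $\epsilon$ is small.

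The ball $B_{K\rho}$ contributes at most $C_K\rho^{n-1-\beta}$ to
$\int\psi\,\cP d$. On the other hand $M_t/\rho$ converges to a smooth leaf. So
for each large $K'$ and small $t$,
\[
 \int_{M_t\cap\{K'\rho/2<r<K'\rho\}}\frac{d\,\psi}{r^2}
 \ge c\,\rho^{1+\gamma}(K'\rho)^{n-2-\gamma-\beta}
 =c\,K'^{\gamma'-\beta}\rho^{n-1-\beta}.
\]
Since $\beta<\gamma'$, a large $K'$ absorbs the contribution of $B_{K\rho}$. We
are left with
\[
 J'\le CR^{-2}J+C\int_{N\cap B_{2r_2}}H_N\,r^{-\beta}(1+r/R)^{-2p}+CR^{2p}.
\]
Also $J(t)\to\int_{M_0}d\,\psi$ as $t\to0$. We apply Gronwall's inequality and
sum over small dyadic radii $r_j$:
\[
 J(t)\le CR^{2p}+C\sum_j\cD(r_j)\Bigl(1+\frac{R^2}{r_j^2}\Bigr)
 r_j^{n-\beta}\Bigl(1+\frac{r_j}R\Bigr)^{-2p}\le CR^{m+n-\beta}.
\]
Thus $R^{-n}\int_{\cA_R}w(\cdot,t)\le CR^m$ for $t\le C_4R^2$.

At scale $r\sim\sqrt t$, the function $w_t=u_t$ solves a homogeneous linear
parabolic equation whose coefficients are bounded in every $C^k$. Interior
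estimates bound its supremum by any negative Sobolev norm on a larger cylinder,
and so by the $L^1$ norm of $w$. This gives \eqref{eq-base}.
\end{proof}

\subsection{Proof of the Main Theorem}
Lemma~\ref{lem-harnack} with $\tau=0$ and $R=\sqrt t$ gives the inequality in
(ii). That inequality shows that $\rho=O(t^q)$ implies $\cD(R)=O(R^m)$. By
Lemma~\ref{lem-L1} and Proposition~\ref{prop-H}, $\cD(R)=O(R^m)$ implies
$|H|=O(t^{q-1})$ in $B_{\sqrt t}$. Integrating $\rho'$, this in turn implies
$\rho=O(t^q)$. This proves (iii).

The conditions in (iv) are sufficient by Lemma~\ref{lem-L1} and
Proposition~\ref{prop-H}. They are necessary by (iii) with $m=\gamma+2$, and
because $H\to H_0$ away from the origin. \qed

\subsection{Proof of Corollary~\ref{cor-through}}
Let $\omega(R)=\sup_{Z\cap Q_R}|F|$ for the flow before the singular time. By
hypothesis the flow is regular at all scales $R\le r_0$, for some $r_0>0$, and
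$\omega(R)=o(R^{1+\gamma})$.

We claim that $\omega(R)R^{-2-2\gamma}$ is bounded. If not, choose $R_i\to0$ at
which this ratio tends to infinity and is at least half of its supremum over
$[R_i,r_0]$. Rescale by $R_i$ and apply Lemma~\ref{lem-limit} on larger and
larger cylinders. Then $F/\omega(R_i)$ converges to a radial ancient solution
$G\not\equiv0$ of \eqref{eq-G}, with $|G|\le2K^{2+2\gamma}$ on $Q_K$ for all
$K\ge1$.

Since $H$ is bounded, $M_t$ contains a point with $r\le C|t|$, and there
$|F|\le C|t|^{1+\gamma}$. Hence $G(0,t)\equiv0$. By the interior estimates of
Lemma~\ref{lem-linear}, $\pd_t^jG\equiv0$ for large $j$. The last nonzero
derivative $\pd_t^jG$ is a stationary radial solution that is bounded near
$r=0$, so it is constant. But it vanishes at $r=0$. This contradiction proves
the claim. Interior estimates now give $[u_0]=O(r^{\gamma+1})$.

It remains to check one-sidedness. The hypersurface $M_0\setminus\{0\}$ is real
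analytic. It is not minimal on any open set, since $r$ attains a maximum on each
of its components. So the zeros of $u_0=u_0(r)$ are isolated in $r>0$. Choose a
small $r_1$ with $u_0(r_1)\ne0$. For $t<0$ the profile curve of $M_t$ avoids the
origin, because $M_t$ is smooth and invariant. For $t$ near $0$ it does not meet
the ray that generates $\cC$ at $r=r_1$. By Sturm's theorem \cite{An}, the
number of its intersections with this ray in $B_{r_1}$ is finite and
nonincreasing. Therefore $u_0$ changes sign only finitely often.

So $M_0$ is one-sided with $N=\cC$ and $\cD(R)=O(R^{\gamma+2})$, and the Main
Theorem applies. \qed

\section{Initial data that change sign}\label{sec-sign}

\subsection{Proof of Theorem~\ref{thm-sign}(a)}\label{sec-sign-a}
Let $t_i\to0$. Rescale a solution about $(0,0)$ by $\sqrt{t_i}$, and put
$\kappa_i=t_i^{(m-1)/2}$. By Lemmas~\ref{lem-outer} and~\ref{lem-limit}, a
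subsequence of $F/\kappa_i$ converges to a solution $G$ of \eqref{eq-G} with
$|G|\le C(r^2+t)^{(m+\gamma)/2}$. By the bound on $[u]$, the convergence is
locally uniform up to $t=0$ away from the vertex. So Lemma~\ref{lem-linear}
gives
\begin{equation}\label{eq-G0}
 G(0,t)=\lim_{i\to\infty}t_i^{-(m+\gamma)/2}\kappa_0(t_it).
\end{equation}
As the sequence was arbitrary, for $x\in Z_t$ we have
\[
 F(x)=\kappa_0(t)+o\bigl(t^{(m+\gamma)/2}\bigr)
 \qquad\text{as }t\to0\text{ and }|x|/\sqrt t\to0 .
\]

Under the hypothesis of (a), we may choose $\nu$ so that $\kappa_0>0$. Then
every solution is positive, with $N=\cC$. Propositions~\ref{prop-structure}
and~\ref{prop-unique} give smoothness, uniqueness and convergence to a leaf, and
the last formula identifies the leaf. In particular $\rho\asymp t^q$, so $H$ is
unbounded if $m<\gamma+2$. Lemma~\ref{lem-outer} gives \eqref{eq-base}, so
Proposition~\ref{prop-H} bounds $H$ if $m\ge\gamma+2$. \qed

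\subsection{Proof of Theorem~\ref{thm-sign}(b)}
Put $z=m+\gamma+\sqrt{-1}$. Up to an exponentially small error,
\[
 \kappa_0(t)=\operatorname{Im}
 \frac{\Gamma((n_*+z)/2)}{\Gamma(n_*/2)}(4t)^{z/2}
 =c\,t^{(m+\gamma)/2}\sin\bigl(\tfrac12\log t+\vartheta\bigr),\qquad c\ne0 .
\]
In \S\ref{sec-sign-a} let the $t_i$ be zeros of this sine, and let $Z^i$ be the
rescaled supports. By \eqref{eq-G0}, $G(0,1)=0$ and $\pd_tG(0,1)\ne0$.

\smallskip
\emph{Case 1: $m=\gamma+2$.} Here
$\lambda_i:=\kappa_i^{1/(1+\gamma)}=\sqrt{t_i}$. Given $\epsilon>0$, there is a
$\theta$ such that $|F|\le\epsilon\kappa_i$ on $Z^i\cap Q_\theta(1)$ for large
$i$. By \eqref{eq-regular}, these flows are regular down to the scale
$C\epsilon^{1/(1+\gamma)}\lambda_i$ at time $1$. Hence
$\dist(0,Z^i_1)=o(\lambda_i)$. For fixed small $s>0$ and large $i$,
Lemma~\ref{lem-limit} gives
\[
 \dist(0,Z^i_{1-s})\ge c\,s^{1/(1+\gamma)}\lambda_i .
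\]

Suppose that $|H|\le H_*$ almost everywhere. Test Brakke's inequality with
nonincreasing functions of $r+H_*t$. This shows that $\dist(0,Z_t)$ decreases
with speed at most $H_*$, which becomes $H_*\lambda_i$ after rescaling.
Therefore $cs^{1/(1+\gamma)}\le H_*s$. This is false for small $s$.

\smallskip
\emph{Case 2: invariant solutions.} All limits $G$ are now radial. Let
$P=t+r^2/(2n_*)$, which solves \eqref{eq-G}, and fix a small $\epsilon>0$.
Rescale the solution about $(0,t_*)$ by $R$. We say that it has a
\emph{crossing of amplitude $\kappa\ne0$} there if, in $B_1\times(-1,1)$, it
satisfies $|F-\kappa P|\le\epsilon|\kappa|$ and is a graph with $[u]\le\eta_0$
over $\cA_1$.

We claim that there are $\theta,\eta>0$ such that every crossing with
$|\kappa|\le\eta$ contains a crossing at scale $\theta R$ whose amplitude is at
least twice as large in absolute value. To see this, take a sequence of
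crossings with $\kappa\to0$. By Lemma~\ref{lem-limit}, $F/\kappa$ converges
locally uniformly to a radial solution $G$ with $|G-P|\le\epsilon$. Apply the
interior estimates of Lemma~\ref{lem-linear} to $G-P$. They show that
$G(0,\cdot)$ has a zero $t'=O(\epsilon)$, that
$b=G_t(0,t')=1+O(\epsilon)$, and that
\[
 |G(r,t)-bP(r,t-t')|\le C\epsilon\,(r^2+|t-t'|)^2 .
\]
Rescale about $(0,t')$ by a small fixed $\theta$. Far along the sequence this
gives a crossing of amplitude $b\,\theta^{1-\gamma}\kappa$. Since $\gamma>1$,
the claim follows.

The same Taylor expansion, at the simple zero $(0,1)$ found above, gives a
crossing at time $t_i$ and scale $c\sqrt{t_i}$ for all large $i$. Iterating the
claim, we reach a crossing with $|\kappa|>\eta$ at a scale $R\le\sqrt{t_i}$. In
this crossing, on $r=3/4$, the function $F$ changes by at least
$(1-2\epsilon)\eta$ between the times $\pm1/2$. So the rescaled speed is at
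least $c(\eta)>0$ somewhere. Hence $|H|\ge c/\sqrt{t_i}$ at a smooth point of
the solution, at a time less than $2t_i$. \qed

\section{Appendix}

\subsection{The linear equation on the cone}
For a solution $G$ of \eqref{eq-G} put $\bar G(r,t)=\int_YG\varphi^2$. This is a
radial solution.

\begin{lemma}\label{lem-linear}
Let $G$ be a bounded solution on $\{0<r<1\}\times(-1,0]$.
\begin{enumerate}
\item[(a)] $\bar G$ is a smooth function of $(r^2,t)$. On compact subsets of
$\{r<1\}\times(-1,0]$, each of its derivatives is bounded by $C\sup|G|$.
\item[(b)] $G$ extends continuously to $r=0$, with $G(0,t)=\bar G(0,t)$.
\item[(c)] If $G\ge0$ and $G\not\equiv0$, then $G(0,0)>0$.
\end{enumerate}
If $G$ is a solution for all $r,t>0$ that is bounded by a polynomial and is
continuous up to $t=0$, then
\[
 G(0,t)=\frac{2}{\Gamma(n_*/2)(4t)^{n_*/2}}
 \int_\cC G(\cdot,0)\,\phi_\gamma^2\,e^{-r^2/4t}.
\]
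\end{lemma}

\begin{proof}
The function $r^{2-n_*}$ is a solution that blows up at the vertex, and
$e^{Kt}(1+r^2)^p$ is a supersolution for large $K$. Adding small multiples of
these, we see that the maximum principle holds with no boundary condition at the
vertex, and with polynomial growth at infinity. Radial solutions are therefore
represented by the Bessel heat kernel
\[
 \frac1{2t}(rs)^{1-n_*/2}\,e^{-(r^2+s^2)/4t}\,
 I_{n_*/2-1}\Bigl(\frac{rs}{2t}\Bigr)\,s^{n_*-1}\,ds ,
\]
which is smooth in $r^2$. Duhamel's formula for a cutoff of $\bar G$ gives (a).
Setting $r=0$ gives the last assertion, once (b) is known.

For (b), let $\omega^2=\int_Y(G-\bar G)^2\varphi^2$. The link is connected, so
the angular operator in \eqref{eq-G} has a spectral gap $\mu_2>0$. Where
$\omega>0$,
\[
 \omega_t\le\omega_{rr}+\frac{n_*-1}r\omega_r-\frac{\mu_2}{r^2}\omega .
\]
If $\epsilon(\epsilon+n_*-2)<\mu_2$ and $K$ is large, then $Kr^\epsilon+t_0-t$
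is a supersolution of this inequality for $t\le t_0$. Hence
$\omega\le Cr^\epsilon$, locally uniformly in time. Interior estimates give
$G-\bar G=O(r^\epsilon)$.

For (c), the strong maximum principle gives $\bar G\ge c>0$ on
$\{r=\theta\}\times[-\theta^2,0]$ for a small $\theta$. On
$\{r\le\theta\}\times[-\theta^2,0]$, compare $\bar G$ with the solution
\[
 c\,\theta^{-2}\Bigl(t+\theta^2+\frac{r^2-\theta^2}{2n_*}\Bigr).
\]
It is nonpositive at $t=-\theta^2$, at most $c$ on $r=\theta$, and positive at
$(0,0)$.
\end{proof}

\subsection{The weights \texorpdfstring{$\Psi_b$}{Psi}}\label{sec-weights}
On each of $\Sigma=\Sigma_{\pm1}$ we construct a positive function $\psi_b$ that
equals $\phi_b(y)$ outside a compact set, with
$L_\Sigma\psi_\beta<0<L_\Sigma\psi_{\gamma-\delta}$. Its homogeneous extension
of degree $-b$ equals $\phi_b(y)$ near $\cC$. It is therefore smooth away from
the origin, and \eqref{eq-Psi} follows by homogeneity and compactness. For
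$b=\gamma$ any such positive function will do.

The function $\Phi=|x\cdot\nu_\Sigma|$ is a positive Jacobi field on $\Sigma$.
At infinity,
\[
 \Phi=(1+\gamma+o(1))\phi_\gamma,\qquad
 L_\Sigma\phi_b=\bigl((b-\gamma)(b-\gamma')+o(1)\bigr)\phi_{b+2}.
\]
Choose $R_1$ so that $L_\Sigma\phi_\beta<0$ for $r\ge R_1$. Then choose $c>0$
with $c\Phi<\phi_\beta/4$ on $r=R_1$, and $R_2>R_1$ with $c\Phi>4\phi_\beta$ on
$r=R_2$. Since $\Phi>0$, we can solve $L_\Sigma\xi=-1$ on $\Sigma\cap B_{R_2}$
with zero boundary values. For small $\epsilon$, the function
$c\Phi+\epsilon\xi$ is a positive strict supersolution that satisfies the same
two inequalities.

Let $\mathfrak m(a_1,a_2)$ be a smooth, concave, nondecreasing function on the
positive quadrant that is homogeneous of degree one and equals $\min(a_1,a_2)$
when $a_1/a_2\notin(1/2,2)$. Concavity and homogeneity give
$L_\Sigma\mathfrak m(a_1,a_2)\le\sum_j\pd_j\mathfrak m\cdot L_\Sigma a_j$. So we
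may take $\psi_\beta=c\Phi+\epsilon\xi$ for $r\le R_1$,
$\psi_\beta=\mathfrak m(c\Phi+\epsilon\xi,\phi_\beta)$ for $R_1\le r\le R_2$,
and $\psi_\beta=\phi_\beta$ for $r\ge R_2$.

The function $\psi_{\gamma-\delta}$ is built in the same way, from
$c\Phi-\epsilon\xi$ with $c$ large, $\phi_{\gamma-\delta}$, and a smoothed
maximum.

\end{document}
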